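\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=2.75cm,vmargin=2.75cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\B}{\mathcal B}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{On Papapetrou's problem and time-periodic vacuum spacetimes\\ in dimension five and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $m$ be the Minkowski metric and let $H$ be a time-periodic linearized gravitational wave,
$$\Box H=0\ \ \mbox{in}\ \R^{1+n},\qquad H=O\big(|x|^{-\frac{n-1}{2}}\big),$$
obtained by a smooth superposition of plane waves. For every $n\geq4$ we construct geodesically complete, time-periodic solutions $g=m+\varepsilon H+O(\varepsilon^2)$ of
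$$\mathrm{Ric}(g)=0\ \ \mbox{in}\ \R^{1+n}$$
which converge to $m$ at spatial infinity. For suitable $H$ they have no Killing field. Papapetrou's obstruction to such fields is therefore special to $n=3$. For $n\geq6$ we also obtain quasi-periodic solutions with arbitrary frequencies.
\end{abstract}

\section{Introduction}

This paper is concerned with the Einstein vacuum equation
\begin{equation}
\mathrm{Ric}(g)=0\ \ \text{ in }\ \R^{1+n}\label{E}
\end{equation}
for a Lorentzian metric $g$. We write $m=-dt^2+dx^2$, $r=|x|$ and $\rho=(1+r^2)^{1/2}$. The question we address goes back to Papapetrou \cite{Pa}. Can a solution of (\ref{E}) be free of singularities, oscillate periodically in time, and tend to $m$ as $r\to\infty$?

The classical periodic solutions are the standing Einstein--Rosen waves \cite{ER,St,SC}. They are invariant under translations along an axis, so they do not decay in that direction. Papapetrou looked for decaying solutions, with $n=3$, in the form
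\begin{equation}
g=m+\varepsilon H+\varepsilon^2h^{(2)}+\cdots,\label{exp}
\end{equation}
all terms being periodic in $t$. He found that $h^{(2)}$ cannot vanish at infinity unless $H$ is trivial.

Later rigorous work has confirmed this negative answer. Gibbons and Stewart \cite{GS} and Bi\v c\'ak, Scholtz and Tod \cite{BST} treated periodic spacetimes which are analytic at null infinity. Alexakis and Schlue \cite{AS} removed the analyticity: a periodic, asymptotically flat vacuum spacetime of dimension four, with a regular expansion at spatial infinity, is stationary near infinity. The spatially closed case is due to Galloway \cite{Ga}. The gravitational geons of Wheeler and of Brill and Hartle \cite{Wh,BH} are only approximate solutions, and small localized perturbations of $m$ disperse \cite{LR,CCL}. See \cite{Ch} for the case of a negative cosmological constant. As far as we know, the literature contains no example answering Papapetrou's question positively in any dimension.

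We show that the answer is positive in every spacetime dimension $1+n\geq5$. Roughly speaking, each periodic linearized wave $H$ with the natural decay is the first term (\ref{exp}) of a family of exact periodic solutions. No symmetry is imposed.

The scheme of the proof is the one Liu and Wei \cite{LW}, following Guti\'errez \cite{Gu}, used to construct Dancer's type solutions of semilinear elliptic equations. One starts from decaying solutions of the Helmholtz equation and corrects them by a contraction argument, applying the outgoing resolvent to the oscillating modes and the Newtonian potential to the zero modes. Here the modes are the Fourier coefficients in $t$. There are three additional difficulties. The equation is quasilinear and all modes are coupled, so we replace the resolvent estimates by energy estimates for the periodic operator itself. A gauge condition has to be recovered, although there is no initial surface. Finally, for $n=4$ the waves create a long range potential which depends on the direction. We remove its effect by making the gauge one of the unknowns.

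Several of our tools are borrowed. Wave coordinates and gauge source functions are from \cite{FB,Fr}, and a gauge determined together with the solution appears in \cite{HV}. The two multipliers we use are from \cite{Ste,MS} and \cite{DR}. Regularity under rotations was used for semilinear Helmholtz equations in \cite{GHSZ}.

Let us now describe the linear waves. Let $A(s,\xi)$ be a smooth function on $\R\times S^{n-1}$ with values in the real symmetric $n\times n$ matrices, such that
\[
A(s+2\pi,\xi)=A(s,\xi),\qquad\int_0^{2\pi}A(s,\xi)\,ds=0,\qquad A(s,\xi)\xi=0,\qquad\mathrm{tr}\,A=0 .
\]
Define a symmetric tensor $H$ by $H_{0\alpha}=0$ and
\begin{equation}
H_{ij}(t,x)=\int_{S^{n-1}}A_{ij}(t+x\cdot\xi,\xi)\,d\xi .\label{H}
\end{equation}
It is trace free and divergence free, and $\Box H=0$, where $\Box=-\partial_t^2+\Delta$. Hence it solves the linearization of (\ref{E}). Its $l$-th Fourier coefficient in $t$ solves the Helmholtz equation $\Delta u+l^2u=0$. By stationary phase,
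\begin{equation}
|H|\leq C\rho^{-\frac{n-1}{2}}.\label{Hdecay}
\end{equation}
The same bound holds after applying any number of translation and rotation fields, since these only differentiate $A$ and multiply it by components of $\xi$.

\begin{theorem}\label{main}
Let $n\geq4$, let $H$ be given by (\ref{H}), and let $K\geq4$ be an integer. If $|\varepsilon|$ is sufficiently small, then (\ref{E}) has a solution $g_\varepsilon$ of class $C^K$ which is $2\pi$-periodic in $t$, globally hyperbolic and geodesically complete. It satisfies
\[
|g_\varepsilon-m-\varepsilon H|\leq C\varepsilon^2
\begin{cases}\rho^{-\frac{n-1}{2}},&n\geq5,\\ \rho^{-1}\log(1+\rho),&n=4,\end{cases}
\]
and
\begin{equation}
|\partial^j(g_\varepsilon-m-\varepsilon H)|\leq C\varepsilon^2\rho^{-\frac{n-1}{2}},\qquad1\leq j\leq K.\label{der}
\end{equation}
\end{theorem}

The time dependence of these metrics cannot be removed by a change of coordinates.

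\begin{corollary}\label{cor}
The following statements hold for all sufficiently small $\varepsilon\neq0$.

(i) Suppose that $A(\cdot,\xi_0)\not\equiv0$ and $A(\cdot,-\xi_0)\not\equiv0$ for some $\xi_0$. Then $g_\varepsilon$ has no timelike Killing field on any region $\{r>R\}$.

(ii) Suppose that no nontrivial one-parameter group of rotations preserves the function $\xi\mapsto\int_0^{2\pi}|A(s,\xi)|^2ds$. Then $g_\varepsilon$ has no nonzero Killing field.
\end{corollary}

Both hypotheses hold, for instance, if $A=A_0(\xi)\cos s$ and the support of $A_0$ consists of $2n$ disjoint caps centered at $\pm e_1,\dots,\pm e_n$.

\begin{remark}
The restriction $n\geq4$ is necessary. Let a bar denote the average in $t$. At order $\varepsilon^2$, the averaged $00$ component of (\ref{E}) reads
\[
\Delta\overline{h^{(2)}_{00}}=-\tfrac12\overline{|\partial_tH|^2}.
\]
If $A\not\equiv0$, the integral of $\overline{|\partial_tH|^2}$ over a ball grows like its radius. For $n=3$ the spherical means of $\overline{h^{(2)}_{00}}$ then diverge logarithmically, which is Papapetrou's obstruction. For $n\geq4$ the potential has size $r^{3-n}$. In every dimension the total energy of the waves is infinite, so our solutions are not isolated systems of finite mass.
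\end{remark}

In higher dimensions the averaged part needs no separate treatment. This allows several frequencies, with no arithmetic condition on them. Let $\T^d=(\R/2\pi\mathbb Z)^d$.

\begin{theorem}\label{quasi}
Let $n\geq6$, $K\geq4$ and $\omega\in(0,\infty)^d$. Let $H^1,\dots,H^d$ be waves of the form (\ref{H}). If $|\varepsilon|$ is sufficiently small, then (\ref{E}) has a globally hyperbolic, geodesically complete solution $g_\varepsilon(t,x)=G_\varepsilon(\omega t,x)$, where $G_\varepsilon\in C^K(\T^d\times\R^n)$ and
\[
G_\varepsilon(\vartheta,x)=m+\varepsilon\sum_{j=1}^dH^j(\vartheta_j,\omega_jx)+O\big(\varepsilon^2\rho^{-\frac{n-3}{2}}\big).
\]
\end{theorem}

\begin{remark}
The admissible size of $\varepsilon$ depends on $K$, and we do not prove that $g_\varepsilon$ is $C^\infty$. We also leave open whether, for $n=3$, there are complete non-flat periodic solutions whose curvature tends to zero in all spatial directions while $g_{00}$ is unbounded.
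\end{remark}

Section 2 contains the linear theory and the proof of Theorem \ref{main}. Corollary \ref{cor} and Theorem \ref{quasi} are proved in Section 3. The letter $C$ stands for constants independent of $\varepsilon$ and of the absorption parameter $\mu$ introduced below. Greek indices run from $0$ to $n$, Latin indices from $1$ to $n$, and $\partial=(\partial_t,\nabla)$.

\section{Proof of Theorem \ref{main}}

Recall that in any coordinates
\begin{equation}
R_{\alpha\beta}=-\tfrac12g^{\kappa\lambda}\partial_\kappa\partial_\lambda g_{\alpha\beta}+\tfrac12(\delta^*\Gamma)_{\alpha\beta}+Q_{\alpha\beta},\qquad
\Gamma_\beta=g^{\kappa\lambda}\big(\partial_\kappa g_{\lambda\beta}-\tfrac12\partial_\beta g_{\kappa\lambda}\big).\label{Ric}
\end{equation}
Here $(\delta^*Y)_{\alpha\beta}=\partial_\alpha Y_\beta+\partial_\beta Y_\alpha$, and $Q$ is a quadratic form in $\partial g$ whose coefficients are smooth functions of $g$. We seek the solution in the form
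\[
g=m+h,\qquad h=\varepsilon H+\phi+\delta^*Y,
\]
where $Y=Y(x)$ is a time independent one-form. It will be zero for $n\geq5$, and a linear function of $\phi$ for $n=4$. We first solve the reduced equation
\begin{equation}
g^{\kappa\lambda}\partial_\kappa\partial_\lambda(\varepsilon H+\phi)=2Q-(g^{\kappa\lambda}-m^{\kappa\lambda})\partial_\kappa\partial_\lambda\delta^*Y.\label{red}
\end{equation}
By (\ref{Ric}), it is equivalent to
\begin{equation}
\mathrm{Ric}(g)=\tfrac12\delta^*\Upsilon,\qquad\Upsilon:=\Gamma-\Delta Y.\label{Ups}
\end{equation}
Afterwards we show that $\Upsilon=0$.

In order to use the linear theory again in Section 3, we develop it for functions of $(\vartheta,x)\in\T^d\times\R^n$, with $\partial_t:=\omega\cdot\partial_\vartheta$. The periodic case is $d=1$, $\omega=1$. Let $Z$ denote any of the fields $\partial_{\vartheta_j}$, $\partial_i$, $\Omega_{ij}=x_i\partial_j-x_j\partial_i$, acting on tensors componentwise. They commute with $\Box$. Moreover $[Z,Z']$ is a combination of the $Z$'s, and $[Z,\partial]$ is a combination of the $\partial$'s. We fix
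\[
a=\frac{n-1}{2},\qquad\gamma=\frac18,\qquad\nu=n+d+3 .
\]

\begin{definition}
Let $U_0=\T^d\times\{r<2\}$ and $U_j=\T^d\times\{2^j\leq r<2^{j+1}\}$ for $j\geq1$. Put
\[
[f]_s=\sup_j2^{j(s-\frac n2)}\|f\|_{L^2(U_j)},\qquad\|f\|_B=\sum_j2^{\frac j2}\|f\|_{L^2(U_j)} .
\]
The space $W^N_s$ consists of the functions with
\[
\|f\|_{s,N}:=\sum_{|I|\leq N}[Z^If]_s+\sum_{|I|\leq N-\nu}\|\rho^sZ^If\|_{L^\infty}<+\infty .
\]
\end{definition}

Thus $s$ is a rate of decay, and $\|f\|_B\leq C[f]_{a+1+\gamma}$. If $N\geq2\nu$, each term in Leibniz's formula has a factor which is bounded pointwise, so
\begin{equation}
\|f_1f_2\|_{s_1+s_2,N}\leq C\|f_1\|_{s_1,N}\|f_2\|_{s_2,N}.\label{prod}
\end{equation}
For the same reason, composition with a smooth function vanishing at $0$ is Lipschitz on small balls of $W^N_s$ when $s\geq0$.

Consider an operator
\begin{equation}
P=(m^{\alpha\beta}+k^{\alpha\beta})\partial_\alpha\partial_\beta+l^\alpha\partial_\alpha,\qquad
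\rho^\gamma|k|+\rho^{1+\gamma}(|\partial k|+|l|)\leq\delta,\label{P}
\end{equation}
where $k$ is symmetric and Lipschitz in $(\vartheta,x)$. The unknown may be vector valued, with $l^\alpha$ matrices. For $\mu>0$ let $D_0=\partial_t+\mu$ and $D_i=\partial_i$. A subscript $\mu$ on an operator means that $\partial$ is replaced by $D$. Our basic estimate is a periodic version of the local energy estimate in \cite{Ste,MS}.

\begin{lemma}\label{Mor}
Let $\delta$ be small. Suppose that $\phi,D\phi\in L^2$ and $P_\mu\phi=F_1+F_2\in L^2$. Then
\[
\mu^{\frac12}\|D\phi\|_{L^2}+[D\phi]_a+[\phi]_{a-1}\leq C\big(\|F_1\|_B+\mu^{-\frac12}\|F_2\|_{L^2}\big).
\]
\end{lemma}

\begin{proof}
Denote the left hand side by $E$. For $R=2^j$ set
\[
M\phi=C_0D_0\phi+\frac{x\cdot\nabla\phi+a\phi}{r+R}.
\]
By Friedrichs' lemma, the following integrations by parts need only be checked for smooth $\phi$ with compact support. The adjoint of $D_0$ is $-D_0+2\mu$. Writing $\nabla'$ for the angular part of $\nabla$, we get
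\begin{align*}
-\int\Box_\mu\phi\cdot M\phi={}&\mu\int\Big(C_0|D\phi|^2+2D_0\phi\cdot\frac{x\cdot\nabla\phi+a\phi}{r+R}\Big)\\
&+\int\Big(\frac{R\,|D\phi|^2}{2(r+R)^2}+\frac{r\,|\nabla'\phi|^2}{(r+R)^2}+\frac a2\,\frac{(n-3)r+(n-1)R}{r(r+R)^3}|\phi|^2\Big).
\end{align*}
By Hardy's inequality, the first line is at least $\mu\|D\phi\|_{L^2}^2$ if $C_0$ is a large constant. The second line is bounded below by a multiple of $\int_{U_j}(R^{-1}|D\phi|^2+R^{-3}|\phi|^2)$.

In the terms containing $k$ we integrate by parts until only first derivatives of $\phi$ remain. The coefficients of $M\phi$ in front of $D\phi$ are bounded and have gradient $O(\rho^{-1})$. The coefficient of $\phi$ is $O(\rho^{-1})$ and has gradient $O(\rho^{-2})$. These bounds are uniform in $R$, so
\[
\Big|\int(P_\mu-\Box_\mu)\phi\cdot M\phi\Big|\leq C\delta\Big(\mu\|D\phi\|_{L^2}^2+\int\rho^{-1-\gamma}\big(|D\phi|^2+\rho^{-2}|\phi|^2\big)\Big)\leq C\delta E^2 .
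\]
Finally, $|\int(F_1+F_2)\cdot M\phi|\leq C(\|F_1\|_B+\mu^{-1/2}\|F_2\|_{L^2})E$. Take the supremum over $j$ and absorb $C\delta E^2$.
\end{proof}

\begin{definition}
A function $\phi\in C^2$ is called outgoing if
\[
[\partial\phi]_a+[\phi]_{a-1+\gamma/2}+[(\partial_t+\partial_r)\phi]_{a+\gamma/2}<+\infty .
\]
\end{definition}

\begin{lemma}\label{uniq}
Let $\delta$ be small. If $\phi$ is outgoing and $P\phi=0$, then $\phi=0$.
\end{lemma}

\begin{proof}
Put $\tau=t-\rho$ and $\tilde g^{\alpha\beta}=m^{\alpha\beta}+k^{\alpha\beta}$. Then
\[
P_\mu(e^{-\mu\rho}\phi)=e^{-\mu\rho}\Big(2\mu\,\tilde g^{\alpha\beta}\partial_\alpha\tau\,\partial_\beta\phi+\mu(P\tau)\phi+\mu^2\tilde g^{\alpha\beta}\partial_\alpha\tau\,\partial_\beta\tau\,\phi\Big).
\]
We have
\[
\tilde g^{\alpha\beta}\partial_\alpha\tau\,\partial_\beta\phi=-(\partial_t+\partial_r)\phi+O(\rho^{-\gamma}|\partial\phi|),\quad P\tau=O(\rho^{-1}),\quad\tilde g^{\alpha\beta}\partial_\alpha\tau\,\partial_\beta\tau=O(\rho^{-\gamma}).
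\]
Since $\phi$ is outgoing, it follows that
\[
\|P_\mu(e^{-\mu\rho}\phi)\|_B\leq C\sum_j\mu2^j(1+\mu2^j)e^{-\mu2^j}2^{-j\gamma/2}\leq C\mu^{\gamma/2}.
\]
Apply Lemma \ref{Mor} to $e^{-\mu\rho}\phi$ and let $\mu\to0$.
\end{proof}

To commute with the rotations we need more structure. We consider operators $P=\Box+\B$ with
\begin{equation}
\B=\sum_{\alpha,V}b^{\alpha V}\partial_\alpha V+\sum_\alpha b^\alpha\partial_\alpha,\qquad V\in\{\partial_i,\Omega_{ij}\},\label{B}
\end{equation}
and we measure them by
\[
|\B|_N:=\sum\|b^{\alpha V}\|_{1+\gamma,N}+\sum\|b^\alpha\|_{1+\gamma,N}+\sum\|\rho^{2+\gamma}\partial b^{\alpha\Omega_{ij}}\|_{L^\infty}.
\]
Such an operator has the form (\ref{P}) with $\delta=C|\B|_N$.

\begin{lemma}\label{lin}
Let $N\geq2\nu+1$ and let $|\B|_N$ be small. For each $F\in W^N_{a+1+\gamma}$, the equation $(\Box+\B)\phi=F$ has a unique outgoing solution. Its derivatives $\partial\phi$ are also outgoing, and
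\[
\|\partial\phi\|_{a,N}+\|\phi\|_{a-1,N}\leq C\|F\|_{a+1+\gamma,N}.
\]
\end{lemma}

\begin{proof}
Uniqueness is Lemma \ref{uniq}. For existence, we first assume that $F$ and the coefficients $b$ belong to $C_c^\infty$, and we solve $P_\mu\phi=F$. Write $\delta=|\B|_N$ and $\|F\|=\|F\|_{a+1+\gamma,N}$. Observe that $[Z^I,\B_\mu]\phi$ is a linear combination of terms
\begin{equation}
(Z^Jb)\,DZ^L\phi,\qquad|J|,|L|\leq|I|,\quad|J|+|L|\leq|I|+1 .\label{comm}
\end{equation}

\emph{Step 1. Solvability for $\mu>0$.} Let $\mathcal Y$ be the space of $f$ with $Z^If\in L^2$ for $|I|\leq N$. Let $\mathcal X$ be the space of $\phi$ with $\phi,\partial\phi,P\phi\in\mathcal Y$. Since $P_\mu-P$ has order one, $P_\mu:\mathcal X\to\mathcal Y$ is bounded and depends continuously on $\mu$.

For large $\mu$ it is invertible. Indeed, for each $\vartheta$ one solves the hyperbolic equation with coefficients evaluated at $\vartheta+\omega t$, source $e^{\mu t}f(\vartheta+\omega t,x)$ and zero data at $t=-\infty$. The standard energy estimates \cite[Section 6.3]{Ho} show that the values at $t=0$ define a solution in $\mathcal X$.

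Now apply Lemma \ref{Mor} to $Z^I\phi$, by induction on $|I|$. The terms (\ref{comm}) with $|L|=|I|$ have $|J|\leq1$. We put them in $F_1$ and absorb them, using the smallness of $\delta$. The other terms are put in $F_2$ and are bounded by the induction hypothesis. This gives an a priori estimate for $P_\mu:\mathcal X\to\mathcal Y$, locally uniformly in $\mu>0$. By the method of continuity, $P_\mu$ is invertible for all $\mu>0$.

\emph{Step 2. Uniform mean square bounds.} For the solution of $P_\mu\phi=F$, set
\[
\mathcal N=\sum_{|I|\leq N}\big([DZ^I\phi]_a+[Z^I\phi]_{a-1}\big),\qquad\mathcal E=\|D\phi\|_{a,N}+\|\phi\|_{a-1,N}.
\]
Both are finite, because $\phi\in\mathcal X$ and Sobolev's inequality holds on $\T^d\times S^{n-1}\times[r,r+1]$. In each term (\ref{comm}), either $|J|\leq N-\nu$ or $|L|\leq N-\nu$. Hence its $B$ norm is at most $C\delta\mathcal E$. Lemma \ref{Mor} and (\ref{prod}) give
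\begin{equation}
\mathcal N+\|F-\B_\mu\phi\|_{a+1+\gamma,N-1}\leq C\|F\|+C\delta\mathcal E=:\mathcal M.\label{step2}
\end{equation}

\emph{Step 3. Uniform pointwise bounds.} Let $|I|\leq N-2$. For $r\geq1$ put
\[
\psi=r^aZ^I\phi,\qquad w_\pm=(D_0\pm\partial_r)\psi,\qquad G=r^aZ^I(F-\B_\mu\phi).
\]
With the positive operator $\Lambda=-\Delta_{S^{n-1}}+a(a-1)$, the equation becomes
\begin{equation}
(\pm\partial_r-D_0)w_\pm=G+r^{-2}\Lambda\psi .\label{w}
\end{equation}
In this step and the next, norms and scalar products of $\psi$, $w_\pm$, $G$ are taken in $L^2(\T^d\times S^{n-1})$ at fixed $r$. Since $\langle D_0w,w\rangle=\mu\|w\|^2\geq0$, we have
\[
\pm\partial_r\|w_\pm\|\geq-\|G\|-r^{-2}\|\Lambda\psi\|.
\]
Let $r\geq2$. By (\ref{step2}) and the Cauchy--Schwarz inequality, the integral of $\|G\|+r^{-2}\|\Lambda\psi\|$ over $[r/2,2r]$ is at most $C\mathcal M$. So are the averages of $\|w_\pm\|$ over this interval. We compare $w_+(r)$ with its values on $[r,2r]$, and $w_-(r)$ with its values on $[r/2,r]$. This yields $\|w_\pm(r)\|\leq C\mathcal M$.

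The one dimensional Sobolev inequality on $[r,2r]$ gives $\|r^{a-1}Z^J\phi\|\leq C\mathcal N$ for $|J|\leq N$. Since $|\nabla'u|\leq r^{-1}\sum|\Omega_{ij}u|$, we obtain $\|r^aDZ^I\phi\|\leq C\mathcal M$. Sobolev's inequality on $\T^d\times S^{n-1}$, and on $U_0$, now bounds the pointwise part of $\mathcal E$ by $C\mathcal M$. Thus $\mathcal E\leq C\|F\|+C\delta\mathcal E$, and so $\mathcal E\leq C\|F\|$.

\emph{Step 4. The outgoing condition.} We use the weight of \cite{DR}. Let $|I|\leq1$ and $q=\langle\Lambda\psi,\psi\rangle$. Pairing (\ref{w}) with $w_+$ gives
\[
\tfrac12\partial_r\big(\|w_+\|^2-r^{-2}q\big)=\mu\big(\|w_+\|^2+r^{-2}q\big)+r^{-3}q+\langle G,w_+\rangle .
\]
Multiply by $r^\gamma$ and integrate. Both $\|w_+\|^2$ and $r^{-2}q$ are integrable in $r$, so the boundary term vanishes along a sequence $r\to\infty$. Therefore
\[
\frac\gamma2\int_1^\infty r^{\gamma-1}\|w_+\|^2dr+\Big(1-\frac\gamma2\Big)\int_1^\infty r^{\gamma-3}q\,dr\leq\frac12q(1)+\int_1^\infty r^\gamma\|G\|\,\|w_+\|\,dr .
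\]
Here $q(1)+\int_1^\infty r^{1+\gamma}\|G\|^2dr\leq C\|F\|^2$ by (\ref{step2}) and Step 3. We conclude that
\[
[Z^I\phi]_{a-1+\gamma/2}+[(D_0+\partial_r)Z^I\phi]_{a+\gamma/2}\leq C\|F\|,\qquad|I|\leq1 .
\]

For general $b$ and $F$, we mollify with a kernel radial in $x$ and cut off at a large radius. This increases $|\B|_N$ and $\|F\|$ by at most a fixed factor. We remove the approximation and let $\mu\to0$ at the same time. A subsequence of the solutions converges in $C^2_{loc}$, and the bounds of Steps 2--4 pass to the limit.
\end{proof}

For the rest of this section $d=1$ and $\omega=1$, and $\bar f$ is the average of $f$ in $t$. Integration in $t$ gives
\begin{equation}
\|f-\bar f\|_{s,N}\leq C\|\partial_tf\|_{s,N}.\label{Poin}
\end{equation}
So the oscillating part of $\phi$ decays as fast as $\partial\phi$. The average will be estimated separately.

\begin{definition}
Let $\sigma=1$ if $n=4$, and $\sigma=a$ if $n\geq5$. The space $X^N$ consists of the periodic symmetric tensors $\phi$ with
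\[
\|\phi\|_{X^N}:=\|\partial\phi\|_{a,N}+\|\bar\phi\|_{\sigma,N}+\|\partial\bar\phi\|_{\sigma+1,N}+\|\partial^2\bar\phi\|_{\sigma+2,N-1}<+\infty .
\]
\end{definition}

Note that $a+1+\gamma\leq\sigma+2\leq2a<n$. When $n=4$, the average $\bar\phi$ decays only like $r^{-1}$, which is too slow for a coefficient $b$ in (\ref{B}). The role of $Y$ is to cancel the components which matter. We put $\theta=x/r$, and an index $r$ means contraction with $\theta$.

\begin{lemma}\label{gauge}
Let $n=4$ and $N\geq2\nu+1$. There is a linear map $\phi\mapsto Y$, independent of $N$, with
\[
\sum_{j=1}^3\|\partial^jY\|_{j-\frac14,N}\leq C\|\phi\|_{X^N},\qquad|\partial Y|\leq C\rho^{-1}\log(1+\rho)\|\phi\|_{X^N}.
\]
Moreover, for $\bar h=\bar\phi+\delta^*Y$, the functions $\bar h_{0r}$ and $\bar h_{00}+\bar h_{rr}$ are bounded by $C\|\phi\|_{X^N}$ in $W^N_{1+\gamma}$ on $\{r\geq1\}$.
\end{lemma}

\begin{proof}
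Let $\chi_j$ be a radial dyadic partition of unity, with $\chi_j$ supported in $2^{j-1}\leq r\leq2^{j+1}$ for $j\geq2$. Let $\varrho_j$ be the rescaling of a fixed radial mollifier to the radius $2^{7j/8-4}$. Define
\[
Sv=\sum_{j\geq2}\varrho_j*(\chi_jv),\qquad(Tf)(r\theta)=\int_0^rf(s\theta)\,ds,
\]
and
\[
Y_0=-TS\bar\phi_{0r},\qquad Y_i=-\tfrac12\theta_i\,TS(\bar\phi_{00}+\bar\phi_{rr}).
\]
Let $v$ be $\bar\phi_{0r}$ or $\bar\phi_{00}+\bar\phi_{rr}$. Then $v\in W^N_1$ and $\nabla v\in W^N_2$ on $\{r\geq1\}$, and $Sv$ is supported in this set. Convolution with $\varrho_j$ commutes with all $Z$. The usual estimates for mollifiers, in $L^2$ and in $L^\infty$, therefore give
\[
v-Sv\in W^N_{9/8},\qquad Sv\in W^N_1,\qquad\nabla^iSv\in W^N_{2+\frac78(i-1)}\quad(i\geq1),
\]
with norms at most $C\|\phi\|_{X^N}$. Since $(\delta^*Y)_{00}=0$, $(\delta^*Y)_{0r}=\partial_rY_0$ and $(\delta^*Y)_{rr}=2\partial_rY_r$, each of the two functions in the statement equals the corresponding $v-Sv$. This proves the last assertion.

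The same bounds show that $\rho^i\nabla^iSv\in W^N_{3/4}$ for $i\leq3$. On $\{r\geq1\}$ we may use $\partial_r$ in place of the $\partial_i$ in the definition of the norms. The operator $T$ commutes with the rotations and satisfies $\partial_rT=\mathrm{Id}$. Hence, on functions supported in $\{r\geq1\}$, it maps $W^N_{3/4}$ to $W^N_{-1/4}$. Expressing $r^j\nabla^j$ through $r\partial_r$ and the $\Omega_{il}$, we obtain the bounds for $\partial^jY$. The logarithmic bound follows from $|Sv|+|\Omega_{il}Sv|\leq C\rho^{-1}\|\phi\|_{X^N}$.
\end{proof}

From now on $Y$ is given by Lemma \ref{gauge} if $n=4$, and $Y=0$ if $n\geq5$. Let $s_0=3/4$ in the first case and $s_0=a$ in the second. Put $\eta=|\varepsilon|+\|\phi\|_{X^N}$. Since $\bar H=0$, it follows from (\ref{Hdecay}) and (\ref{Poin}) that
\begin{equation}
\|h\|_{s_0,N}+\|\partial h\|_{a,N}+\|h-\bar h\|_{a,N}+\|\partial\bar h\|_{s_0+1,N}\leq C\eta .\label{h}
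\end{equation}
For small $h$ define $k(h)$ by $-g^{\alpha\beta}/g^{00}=m^{\alpha\beta}+k^{\alpha\beta}(h)$. Then
\begin{equation}
k^{00}=0,\qquad k^{0i}=h_{0i}+O(|h|^2),\qquad k^{ij}=-h_{ij}-h_{00}\delta_{ij}+O(|h|^2).\label{k}
\end{equation}
After division by $-g^{00}$, equation (\ref{red}) becomes
\begin{equation}
(\Box+\B_\phi)\phi=F_\phi-\varepsilon\B_\phi H,\qquad\B_\phi=k^{\alpha\beta}(h)\partial_\alpha\partial_\beta,\label{fix}
\end{equation}
where $F_\phi$ is the right hand side of (\ref{red}) divided by $-g^{00}$.

\begin{lemma}\label{non}
Let $N\geq2\nu+1$ and let $\eta$ be small. Then $\B_\phi$ has the form (\ref{B}), and
\[
|\B_\phi|_N\leq C\eta,\qquad\|F_\phi\|_{\sigma+2,N}\leq C\eta^2 .
\]
If also $\|\phi'\|_{X^N}\leq\eta$, then
\[
|\B_\phi-\B_{\phi'}|_N\leq C\|\phi-\phi'\|_{X^N},\qquad\|F_\phi-F_{\phi'}\|_{\sigma+2,N}\leq C\eta\|\phi-\phi'\|_{X^N}.
\]
\end{lemma}

\begin{proof}
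By (\ref{prod}) and (\ref{h}), $Q\in W^N_{2a}$. For $n=4$, the term containing $Y$ belongs to $W^N_{3/4+11/4}\subset W^N_3$. This gives the bound for $F_\phi$.

The coefficients $k(h)-k(\bar h)$ lie in $W^N_a\subset W^N_{1+\gamma}$, and $k^{00}=0$. So they can be taken as coefficients $b^{\alpha\partial_i}$. The same is true of $k(\bar h)$ if $n\geq5$, and of $k(\bar h)$ cut off to a fixed ball if $n=4$. It remains to consider $k=k(\bar h)$ for $n=4$ and $r\geq1$. Using $\partial_j=\theta_j\theta_l\partial_l+r^{-1}\theta_l\Omega_{lj}$ in each spatial index, we find
\[
k^{\alpha\beta}\partial_\alpha\partial_\beta=2k^{0r}\theta_i\,\partial_t\partial_i+k^{rr}\theta_i\theta_j\,\partial_i\partial_j+\B'.
\]
Here $\B'$ is a sum of terms $b\,\partial_\alpha\Omega_{ij}$ and $b\,\partial_\alpha$, each $b$ being $r^{-1}$ times a component of $k$ times a polynomial in $\theta$. By (\ref{h}), such a $b$ lies in $W^N_{7/4}$ and satisfies $|\partial b|\leq C\eta\rho^{-11/4}$. By (\ref{k}),
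\[
k^{0r}=\bar h_{0r}+O(|\bar h|^2),\qquad k^{rr}=-(\bar h_{00}+\bar h_{rr})+O(|\bar h|^2).
\]
The linear terms lie in $W^N_{1+\gamma}$ by Lemma \ref{gauge}, and the quadratic terms lie in $W^N_{3/2}$. This gives the bound for $\B_\phi$.

All these expressions are obtained from $(\varepsilon,\phi)$ by bounded linear maps, products and smooth compositions, and $F_\phi$ is at least quadratic. The estimates for differences therefore follow from (\ref{prod}) in the same way.
\end{proof}

Next we improve the estimate of Lemma \ref{lin} for the zero mode.

\begin{lemma}\label{mean}
Under the assumptions of Lemma \ref{non}, the outgoing solution of $(\Box+\B_\phi)u=F$ satisfies
\[
\|u\|_{X^N}\leq C\big(\|F\|_{a+1+\gamma,N}+\|\bar F\|_{\sigma+2,N-1}\big).
\]
\end{lemma}

\begin{proof}
We use the following estimate for time independent functions. If $2<s<n$, $\Delta v=f$ and $[v]_{a-1}<+\infty$, then
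\begin{equation}
\|v\|_{s-2,N}+\|\nabla v\|_{s-1,N}+\|\nabla^2v\|_{s,N-1}\leq C\|f\|_{s,N-1}.\label{ell}
\end{equation}
Indeed, $v$ is the Newtonian potential of $f$ by Liouville's theorem. For $|i-j|\geq2$, the part of $f$ in $U_i$ contributes at most $C2^{(2-n)\max(i,j)}2^{i(n-s)}[f]_s$ to $|v|$ on $U_j$. These contributions sum to $C2^{j(2-s)}[f]_s$, and the neighboring annuli are handled by Young's inequality. The rescaled interior $H^2$ estimate then gives
\[
[v]_{s-2}+[\nabla v]_{s-1}+[\nabla^2v]_s\leq C[f]_s.
\]
Apply this to $Z^Iv$ for $|I|\leq N-1$, and use $|Zu|\leq C\rho|\nabla u|$ for the last derivative. The pointwise bounds for $v$ and $\nabla v$ follow from Sobolev's inequality on $[r,2r]$ and on $S^{n-1}$. Those for $\nabla^2v$ follow from $|\nabla^2u|\leq C|\Delta u|+Cr^{-1}\sum_{|I|\leq1}|\nabla Z^Iu|$ for $r\geq1$. This proves (\ref{ell}).

Lemma \ref{lin} bounds $\|\partial u\|_{a,N}$ and $[u]_{a-1}$. Since $k(\bar h)$ does not depend on $t$,
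\begin{equation}
\overline{\B_\phi u}=k^{ij}(\bar h)\partial_i\partial_j\bar u+\overline{\big(k(h)-k(\bar h)\big)^{\alpha\beta}\partial_\alpha\partial_\beta u}\,,\label{avg}
\end{equation}
and $\Delta\bar u=\bar F-\overline{\B_\phi u}$. The last term in (\ref{avg}) lies in $W^{N-1}_{2a}\subset W^{N-1}_{\sigma+2}$. The first lies in $W^{N-1}_{s_0+a}$. For $n\geq5$ this is contained in $W^{N-1}_{\sigma+2}$, and (\ref{ell}) with $s=\sigma+2$ finishes the proof. For $n=4$ we first use (\ref{ell}) with $s=9/4$. It gives $\nabla^2\bar u\in W^{N-1}_{9/4}$, so the first term in (\ref{avg}) lies in $W^{N-1}_3$. Then we use (\ref{ell}) with $s=3$.
\end{proof}

We can now set up the fixed point argument.

\begin{proof}[Proof of Theorem \ref{main}]
Fix $N=2\nu+K$. For $\|\phi\|_{X^N}\leq|\varepsilon|$, let $\Phi(\phi)$ be the outgoing solution $u$ of
\[
(\Box+\B_\phi)u=F_\phi-\varepsilon\B_\phi H .
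\]
By (\ref{Hdecay}) and Lemma \ref{non}, the right hand side is $O(\varepsilon^2)$ in $W^N_{a+1+\gamma}$. Its average is $O(\varepsilon^2)$ in $W^{N-1}_{\sigma+2}$, by (\ref{avg}) and $\bar H=0$. Lemma \ref{mean} gives
\begin{equation}
\|\Phi(\phi)\|_{X^N}\leq C\varepsilon^2 .\label{self}
\end{equation}
So $\Phi$ maps the ball of radius $|\varepsilon|$ in $X^N$ into itself.

For two elements $\phi,\phi'$ of this ball, the difference $\Phi(\phi)-\Phi(\phi')$ is outgoing, and
\[
(\Box+\B_\phi)\big(\Phi(\phi)-\Phi(\phi')\big)=F_\phi-F_{\phi'}-(\B_\phi-\B_{\phi'})\big(\varepsilon H+\Phi(\phi')\big).
\]
We have $\|\varepsilon H+\Phi(\phi')\|_{X^N}\leq C|\varepsilon|$. By Lemma \ref{non} at the level $N-1$, the right hand side is bounded by $C|\varepsilon|\,\|\phi-\phi'\|_{X^{N-1}}$ in $W^{N-1}_{a+1+\gamma}$. Its average obeys the same bound in $W^{N-2}_{\sigma+2}$. To see this, subtract the formulas (\ref{avg}) for $\phi$ and $\phi'$, with $u=\varepsilon H+\Phi(\phi')$. The first terms are controlled by $\|\partial^2\bar u\|_{\sigma+2,N-1}$, and the last terms by the Lipschitz dependence of $k(h)-k(\bar h)\in W^{N-1}_a$ on $\phi\in X^{N-1}$. Lemma \ref{mean} at the level $N-1$ now shows that $\Phi$ is a contraction for the norm of $X^{N-1}$.

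The ball is complete for this norm, by lower semicontinuity. Hence $\Phi$ has a fixed point $\phi$. It solves (\ref{red}), and $\partial\phi$ is outgoing. The estimates stated in the theorem follow from (\ref{self}), (\ref{Poin}) and Lemma \ref{gauge}.

Next we prove that $\Upsilon=0$. Insert (\ref{Ups}) into the contracted Bianchi identity
\[
g^{\kappa\lambda}\big(\nabla_\kappa R_{\lambda\beta}-\tfrac12\nabla_\beta R_{\kappa\lambda}\big)=0,
\]
where $\nabla$ is, in this formula only, the connection of $g$. All second derivatives of $\Upsilon$ cancel except $\frac12g^{\kappa\lambda}\partial_\kappa\partial_\lambda\Upsilon_\beta$. The remaining terms are products of Christoffel symbols with $\partial\Upsilon$. No term of order zero appears, because $\delta^*$ was defined with partial derivatives. After division by $-g^{00}$, we see from (\ref{h}) that $P\Upsilon=0$ for an operator (\ref{P}) with $\delta\leq C|\varepsilon|$.

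The linear part $\partial^\kappa h_{\kappa\beta}-\frac12\partial_\beta h^\kappa{}_\kappa$ of $\Gamma_\beta$ vanishes on $H$, and equals $\Delta Y_\beta$ on $\delta^*Y$. Thus
\[
\Upsilon_\beta=\partial^\kappa\phi_{\kappa\beta}-\tfrac12\partial_\beta\phi^\kappa{}_\kappa+(g^{\kappa\lambda}-m^{\kappa\lambda})\big(\partial_\kappa h_{\lambda\beta}-\tfrac12\partial_\beta h_{\kappa\lambda}\big),
\]
with indices on $\partial$ and $\phi$ raised by $m$. The first two terms are outgoing. So is the last, since it lies in $W^N_{a+s_0}$. Lemma \ref{uniq} gives $\Upsilon=0$, and (\ref{Ups}) gives $\mathrm{Ric}(g)=0$.

It remains to check the global properties. They use only the bounds
\begin{equation}
|g-m|\leq C|\varepsilon|,\qquad|\partial g|\leq C|\varepsilon|\rho^{-1-\gamma}.\label{geo}
\end{equation}
Along causal curves $t$ is monotone and $|dx/dt|\leq2$. So the slices $\{t=\mathrm{const}\}$ are Cauchy hypersurfaces.

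Suppose that a geodesic, of any causal type, cannot be continued beyond a finite value $s_*$ of its affine parameter. Let $v$ be its velocity and $|v|$ the Euclidean length. Then $|v|$ is unbounded, and $|dv/ds|\leq C|v|^2$ forces $|v|\geq c/(s_*-s)$. As $g(v,v)$ is constant, near $s_*$ the geodesic can be parametrized by $t$, with $\frac12\leq|x'(t)|\leq2$. We may assume that $t$ increases, and then $t\to\infty$ because $\int|v|\,ds=\infty$. The geodesic equation and (\ref{geo}) give
\[
|x''(t)|+\Big|\frac d{dt}\log|v|\Big|\leq C|\varepsilon|\rho^{-1-\gamma}.
\]
Hence $(|x|^2/2)''=|x'|^2+x\cdot x''\geq\frac18$, so that $|x|\geq ct$ for large $t$. It follows that $\int\rho^{-1-\gamma}dt<\infty$ and that $|v|$ is bounded. This contradiction proves completeness.
\end{proof}

\section{Proof of Corollary \ref{cor} and Theorem \ref{quasi}}

We begin with the corollary. Let $\mathcal R$ be the linearized curvature tensor of $H$, so that $\mathcal R_{0i0j}=-\frac12\partial_t^2H_{ij}$. By (\ref{der}),
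\begin{equation}
\mathrm{Riem}(g_\varepsilon)=\varepsilon\mathcal R+O(\varepsilon^2\rho^{-a}),\label{curv}
\end{equation}
and the same holds for the first derivatives. We need a compactness property of Killing fields.

\begin{lemma}\label{Kill}
Let $g_j$ be metrics on connected open sets which contain any given compact subset of $\R^{1+n}$ for large $j$. Suppose that $g_j\to m$ in $C^3_{loc}$, and that $c_j\,\mathrm{Riem}(g_j)\to\mathcal R_\infty$ in $C^1_{loc}$ for some constants $c_j$. Let $X_j$ be a nonzero Killing field of $g_j$. Then, after multiplication by constants, a subsequence of $X_j$ converges in $C^1_{loc}$ to a nonzero Killing field $X$ of $m$ with $\mathcal L_X\mathcal R_\infty=0$.
\end{lemma}

\begin{proof}
The second covariant derivatives of a Killing field are contractions of the field with the curvature. So its one-jet satisfies a linear ordinary differential equation along every curve. Normalize the one-jet of $X_j$ at the origin to have length one. Then $X_j$ is bounded in $C^2_{loc}$, and a subsequence converges in $C^1_{loc}$ to a nonzero Killing field of $m$. We can pass to the limit in $\mathcal L_{X_j}(c_j\mathrm{Riem}(g_j))=0$.
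\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(i) Suppose that $0\neq\varepsilon_j\to0$ and that $g_{\varepsilon_j}$ has a timelike Killing field on $\{r>R_j\}$. Choose $r_j\in2\pi\mathbb Z$ with $r_j\geq2R_j$ and $r_j\to\infty$. By stationary phase,
\[
r_j^aH(t,r_j\xi_0+x)\to A_+(t+x\cdot\xi_0)+A_-(t-x\cdot\xi_0)\quad\text{in }C^\infty_{loc}.
\]
The Fourier coefficients of $A_\pm$ are those of $A(\cdot,\pm\xi_0)$ multiplied by nonzero numbers. So neither $A_+$ nor $A_-$ is constant. In view of (\ref{curv}), Lemma \ref{Kill} applies to the metrics translated by $r_j\xi_0$, with $c_j=r_j^a/\varepsilon_j$.

The limit $X$ is nowhere spacelike. Hence the range of its linear part contains no spacelike vector, and has dimension at most one. An element of the Lorentz algebra has even rank, so the linear part vanishes. Thus $X=(X^0,X')$ is a constant causal vector. The $0i0j$ components of $\mathcal L_X\mathcal R_\infty=0$ read
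\[
(X^0+X'\cdot\xi_0)A_+'''(t+x\cdot\xi_0)+(X^0-X'\cdot\xi_0)A_-'''(t-x\cdot\xi_0)=0 .
\]
The two arguments are independent variables, and $A_\pm'''$ are not constant. Both coefficients therefore vanish, and $X^0=0$. This is impossible for a nonzero causal vector.

(ii) Suppose that $0\neq\varepsilon_j\to0$ and that each $g_{\varepsilon_j}$ has a nonzero Killing field. Lemma \ref{Kill}, with $c_j=1/\varepsilon_j$, gives a nontrivial one-parameter subgroup of the Poincar\'e group which preserves $\mathcal R$. The space-time Fourier transform of $\mathcal R$ is carried by the spheres $\{l(1,\xi):\xi\in S^{n-1}\}$, $l\in\mathbb Z\setminus\{0\}$. Since $A\not\equiv0$, its support contains a relatively open piece of one of them.

The linear part of the subgroup preserves this support. By continuity it does not change the time frequency on that piece. So the boost vector of its generator is orthogonal to an open set of $\xi$, and must be zero. The subgroup thus consists of spatial rotations combined with translations. It preserves $\mathcal R_{0i0j}$, and hence $H$, because $\bar H=0$.

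Consequently the rotations preserve the norm of each Fourier coefficient $A_l(\xi)$ of $A$. By hypothesis they are trivial. We are left with a translation $(X^0,X')$ such that $X^0+X'\cdot\xi=0$ wherever some $A_l(\xi)\neq0$. Since this is a nonempty open subset of the sphere, the translation is zero, a contradiction.
\end{proof}

Finally we turn to the quasi-periodic solutions. Here the decay of $\phi$ given by Lemma \ref{lin} is already sufficient, so (\ref{Poin}) is not needed and no small divisor occurs.

\begin{proof}[Proof of Theorem \ref{quasi}]
We work on $\T^d\times\R^n$ and set
\[
H(\vartheta,x)=\sum_{j=1}^dH^j(\vartheta_j,\omega_jx),\qquad Y=0,\qquad h=\varepsilon H+\phi .
\]
Then $H$ is trace free and divergence free, $\Box H=0$, and $H\in W^N_a$ for all $N$. Fix $N=2\nu+K$ and use the norm
\[
\|\phi\|_N=\|\partial\phi\|_{a,N}+\|\phi\|_{a-1,N}.
\]
Since $n\geq6$, we have $a-1\geq1+\gamma$. So all coefficients $k(h)$ lie in $W^N_{1+\gamma}$, and $\B_\phi$ has the form (\ref{B}) with no rotation terms. Also $F_\phi\in W^N_{2a}\subset W^N_{a+1+\gamma}$. By (\ref{prod}), on the ball $\|\phi\|_N\leq|\varepsilon|$ we have
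\[
|\B_\phi|_N\leq C|\varepsilon|,\qquad\|F_\phi-\varepsilon\B_\phi H\|_{a+1+\gamma,N}\leq C\varepsilon^2,
\]
and
\[
|\varepsilon|\,|\B_\phi-\B_{\phi'}|_{N-1}+\|F_\phi-F_{\phi'}\|_{a+1+\gamma,N-1}\leq C|\varepsilon|\,\|\phi-\phi'\|_{N-1}.
\]
Define $\Phi$ as in Section 2. By Lemma \ref{lin}, it maps this ball into itself and is a contraction for $\|\cdot\|_{N-1}$. Its fixed point solves (\ref{red}), satisfies $\|\phi\|_N\leq C\varepsilon^2$, and has outgoing derivatives.

The Bianchi identity holds along each line $t\mapsto\vartheta+\omega t$. It gives $P\Upsilon=0$ on $\T^d\times\R^n$, with $P$ as in (\ref{P}). The linear part of $\Upsilon$ is a combination of the $\partial\phi$, and the rest lies in $W^N_{2a-1}$. So $\Upsilon$ is outgoing, and it vanishes by Lemma \ref{uniq}. Hence $G_\varepsilon=m+h$ gives a solution of (\ref{E}). The bounds (\ref{geo}) hold, and they imply global hyperbolicity and geodesic completeness as in Section 2.
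\end{proof}

\end{document}
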